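\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title[Every finitely presented group is peripheral in a single one]{Every finitely presented group is peripheral in a single finitely presented group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent There is a finitely presented group whose peripheral subgroups, collected over all its relatively hyperbolic structures, are up to isomorphism exactly the finitely presented groups.

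\medskip

\noindent\footnotesize\textbf{2020 Mathematics Subject Classification: 20F67, 20F10} \\
\emph{Key words and phrases:} relatively hyperbolic group, Higman embedding, stable dimension
\end{abstract}

\maketitle

\section{Introduction}

\emph{Relatively hyperbolic groups} are negatively curved away from the cosets of finitely many subgroups. Gromov \cite{Gromov} proposed them as a common setting for free products and for fundamental groups of cusped hyperbolic manifolds.

In Bowditch's formulation \cite{Bowditch}, a finitely generated group $G$ is \emph{hyperbolic relative to} finitely generated subgroups $P_1,\ldots,P_l$ when it acts on a connected, hyperbolic, fine graph, with finite edge stabilizers and finitely many orbits of edges, so that the infinite $P_i$ represent the conjugacy classes of infinite vertex stabilizers. (A graph is \emph{fine} when each edge is on only finitely many circuits of each length.) We call a subgroup of $G$ \emph{peripheral} when it belongs to some such family.

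Higman \cite{Higman} proved that some finitely presented group contains all the others. Ol'shanskii \cite{Olshanskii} showed that the embeddings can be made undistorted, and Wagner \cite{Wagner} that they can also be made malnormal. Being peripheral asks for much more. A peripheral subgroup is Morse \cite{DS}, is hyperbolically embedded, and is a quasi-retract \cite{DGO}. Dahmani and Guirardel \cite{DG} proved that it is finitely presented whenever the ambient group is. The simplest examples are free factors, and by Grushko's theorem a finitely generated group has only finitely many of those up to isomorphism.

Dunwoody's accessibility theorem \cite{Dunwoody1} suggests that a finite presentation should limit the negatively curved part of a group in other ways too. Three questions test this.

Behrstock, Dru\c{t}u and Mosher \cite[Question~1.5]{BDM} ask whether a finitely presented relatively hyperbolic group is always hyperbolic relative to subgroups that are \emph{NRH}, meaning not hyperbolic relative to any proper subgroups. They show that Dunwoody's inaccessible group \cite{Dunwoody2}, which is not finitely presented, has no such structure. Matsuda, Oguni and Yamagata \cite{MOY} identify these structures with those that refine all others. One exists for every torsion-free one-relator group \cite{OneRel}.

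Osin \cite{Osin} asks whether a group must have a \emph{universal} acylindrical action on a hyperbolic space: one in which every element is loxodromic that is loxodromic for some such action. Abbott \cite{Abbott} showed that Dunwoody's group has none. Abbott, Balasubramanya and Osin \cite{ABO} found a finitely presented group that lacks the related \emph{largest} acylindrical action.

Cordes and Hume \cite{CH} define the \emph{stable dimension} of a group, which bounds the asymptotic dimensions of its stable subgroups. They show it is finite for mapping class groups, right-angled Artin groups and small-cancellation groups, and raise the question of whether it can be infinite. We know of no earlier finitely presented group for which it is.

We show that finite presentability imposes no limit beyond the one found by Dahmani and Guirardel.

\begin{thm}\label{main}
There is a finitely presented group $G$ such that every finitely presented group is isomorphic to a peripheral subgroup of $G$.
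\end{thm}

This settles all three questions for finitely presented groups.

\begin{cor}\label{cor}
Let $G$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item[(i)] Every hyperbolic group is isomorphic to a stable subgroup of $G$. So $G$ has infinite stable dimension.
\item[(ii)] $G$ has no universal acylindrical action.
\item[(iii)] $G$ is not hyperbolic relative to any finite family of NRH subgroups.
\end{enumerate}
\end{cor}

The proof uses presentations whose generators and relators carry a fixed number of indices, each running from $0$ to $n-1$. A geometric step makes such a group peripheral in one that needs \emph{fewer} indices. The indices saved are enough to run a register machine. Kleene's recursion theorem lets that machine carry out the geometric step on its own description. The outcome is a sequence of finitely presented groups $G_n$ in which, for large $n$, $G_{2n}$ is peripheral in $G_n$, and in which any given finitely presented group eventually appears as a free factor.

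The geometric step is a local version of Davis' reflection trick and of his construction of right-angled buildings \cite{Davis1,Davis2}. Its negative curvature comes from the no-square condition, as in \cite{Gromov,Moussong}. The use of the recursion theorem is modelled on the self-simulating automata of G\'acs \cite{Gacs} and the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}.

\section{Proof of the theorem}

Write $P\preceq G$ when $P$ is isomorph to a peripheral subgroup of $G$. We need two facts about this relation. First, $A\preceq A\ast B$ for all finitely generated $A$ and $B$. Second, $\preceq$ is transitive, because one may replace a peripheral subgroup by the members of a peripheral structure on it \cite[Corollary~1.14]{DS}.

We start with the indexed presentations. Throughout, $n\geq 2$ and $[n]:=\{0,\ldots,n-1\}$.

A \emph{$d$-scheme} $\cS$ is a finite set of \emph{letters} together with a finite set of \emph{patterns}. A pattern consists of a set $J\subseteq\{1,\ldots,d\}$ and a non-empty word in symbols $a(t_1,\ldots,t_d)^{\pm1}$. Here $a$ is a letter and each $t_j$ is $0$, or a variable $x_i$ with $1\leq i\leq d$, or $x_i+1$ with $i\in J$. No variable may occur twice within one symbol.

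The finitely presented group $\cS[n]$ has a generator $a(y)$ for each letter $a$ and each $y\in[n]^d$. It has a relator for each pattern and each $x\in[n]^d$ satisfying $x_i+1<n$ for all $i\in J$, obtained by substituting $x$ into the word.

A scheme is \emph{triangular} when the word of every pattern has the form $\alpha\beta\gamma^{-1}$ for positive symbols $\alpha,\beta,\gamma$. It is \emph{simple} when every pattern has an \emph{active} index $i$ such that $J\subseteq\{i\}$ and $t_j=x_j$ for all $j\neq i$ in all its symbols.

\begin{lemma}\label{halve}
From a triangular $d$-scheme $\cS$ one can compute a triangular $d$-scheme $\cS^\times$ such that $\cS^\times[n]\cong\cS[2n]$ for all $n$.
\end{lemma}

\begin{proof}
Take a letter $a_\eta$ for each letter $a$ and each $\eta\in\{0,1\}^d$, and let $a_\eta(y)$ stand for $a(2y+\eta)$. For each pattern and each $\epsilon\in\{0,1\}^d$, substitute $2x_i+\epsilon_i$ for $x_i$ and rewrite in the new letters. A term $x_i+1$ becomes $2x_i+1$ or $2(x_i+1)$ according as $\epsilon_i$ is $0$ or $1$. The condition $2x_i+\epsilon_i+1<2n$ is vacuous in the first case and says $x_i+1<n$ in the second. So we replace $J$ by $\{i\in J : \epsilon_i=1\}$.
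\end{proof}

Next we show that a simple scheme can run a program. Code schemes by natural numbers, and let $\varphi_e$ be the partial computable function with index $e$.

A \emph{register machine} has finitely many states and finitely many registers, each holding a natural number. A state that is not final carries one instruction, of one of two kinds:
\begin{itemize}
\item add $1$ to register $i$ and go to state $s'$;
\item if register $i$ is positive then subtract $1$ from it and go to $s'$, and otherwise go to $s''$.
\end{itemize}
A fixed number of registers suffices for all computations \cite{Minsky}. Precisely, there is a constant $w$ such that from an index for a partial computable function of two variables one can compute a machine for it with two input registers and $w$ work registers. Started with empty work registers, this machine halts exactly when the function is defined. It then has the inputs restored, the value in one work register, and the others empty. Fix $r:=w+2$.

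\begin{lemma}\label{machine}
From $d$ and $e$ one can compute a simple $(d+r)$-scheme $\cU$ with the following property. If $\varphi_e(m)$ is defined and is a triangular $d$-scheme $\cS$, then $\cS[n]$ is a free factor of $\cU[n]$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
Build a machine with registers $x_1,\ldots,x_d,m,\rho$ and $w$ work registers. It has three start states $s_1,s_2,s_3$ and one final state $f$. Started in $s_j$, it does the following.
\begin{enumerate}
\item[1.] It tests that the work registers are empty, and that $\varphi_e(m)$ is a triangular $d$-scheme with a pattern numbered $\rho$. If not, it runs forever.
\item[2.] For each $i$ in the set $J$ of that pattern, it adds $1$ to $x_i$ and subtracts it again.
\item[3.] Let $a(t_1,\ldots,t_d)$ be the $j$-th symbol of the pattern. The machine replaces $(x_1,\ldots,x_d)$ by $(t_1,\ldots,t_d)$, replaces $\rho$ by the number of $a$, empties the work registers, and enters $f$.
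\end{enumerate}
Step~3 is done in place: empty each $x_i$ that does not occur in the symbol, add $1$ where required, and permute by a sequence of swaps through a work register. Which of these operations to perform is decided by a fixed finite list of queries, each a partial computable function of $(m,\rho)$. So $w$ work registers are enough. The machine can be written down from $d$ and $e$ without evaluating $\varphi_e$.

The letters of $\cU$ are the states. So the generators of $\cU[n]$ are the configurations in which all registers are less than $n$. Call the variables $z_1,\ldots,z_{d+r}$. The two kinds of instruction at a state $s$ give the patterns
\begin{align*}
s(\ldots,z_i,\ldots)&=s'(\ldots,z_i+1,\ldots), &&\text{and}\\
s(\ldots,z_i+1,\ldots)&=s'(\ldots,z_i,\ldots), & s(\ldots,0,\ldots)&=s''(\ldots,0,\ldots),
\end{align*}
respectively. Here $J=\{i\}$ if $z_i+1$ occurs, and otherwise $J=\emptyset$. There is one further pattern, $s_1(z)s_2(z)s_3(z)^{-1}$, with $J=\emptyset$. This scheme is simple.

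Fix $m$ and $\cS$ as in the statement. In a halting run from a start state with this $m$, every register value is either at most some $x_i$, or at most $x_i+1$ for some $i\in J$, or bounded in terms of $m$. Take $n$ to exceed that bound, $m$, and the numbers of all the letters and patterns of $\cS$.

The instruction relators identify each configuration with its successor, whenever both are generators. Eliminate them. The generators that remain are classes of configurations. The machine is deterministic and final configurations have no successors. So the class of a final configuration consists precisely of the configurations whose runs reach it with all registers staying below $n$. Call the classes of the configurations $f(y,m,a,0,\ldots,0)$, for $y\in[n]^d$ and $a$ a letter of $\cS$, \emph{relevant}. They correspond bijectively to the generators $a(y)$ of $\cS[n]$.

Suppose one of $s_1(z),s_2(z),s_3(z)$ is in a relevant class. By Steps~1 and~2, $z=(x,m,\rho,0,\ldots,0)$, where $\rho$ is a pattern of $\cS$ and $x_i+1<n$ for all $i\in J$. Conversely, for each such $z$ all three runs stay below $n$, and $s_1(z)s_2(z)s_3(z)^{-1}$ becomes the relator of $\cS[n]$ given by $\rho$ and $x$. So the relators involving any relevant class involve only relevant classes, and they are exactly the relators of $\cS[n]$.
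\end{proof}

We turn to the geometric step. A simplicial complex is \emph{flag-no-square} when every clique in its $1$-skeleton spans a simplex and every $4$-cycle has a diagonal. The property passes to links of simplices and to covering spaces. Dranishnikov \cite{Dranishnikov} showed that every $2$-complex has such a subdivision. We will use the following one.

Bisect the sides of a triangle, and call the six boundary vertices $b_i$, for $i\in\Z/6$, in cyclic order. Add interior vertices $u_i$ and $z$, and triangles $b_ib_{i+1}u_i$, $b_{i+1}u_iu_{i+1}$ and $u_iu_{i+1}z$. The result is a disc $D$ with $13$ vertices and all the symmetries of the triangle.

\begin{lemma}\label{nosquare}
Bisecting every edge of a simplicial $2$-complex and replacing every triangle by $D$ gives a flag-no-square complex.
\end{lemma}

\begin{proof}
Let $u$ be an interior vertex of a copy of $D$. Its neighbours span a cycle of length $5$ or $6$ with no diagonals, so every clique containing $u$ spans a simplex. If $v\neq u$ is not adjacent to $u$, then their common neighbours are pairwise adjacent. For $v$ in the same copy of $D$, this is seen by inspection. For any other $v$, the common neighbours are on $\partial D$, and the neighbours of $u_i$ there are $b_i$ and $b_{i+1}$. So every $4$-cycle through $u$ has a diagonal. The remaining vertices span the bisected $1$-skeleton, which has no cycles shorter than $6$.
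\end{proof}

An \emph{indexing} of a finite simplicial complex $H$ by $k$ indices consists of:
\begin{itemize}
\item for each simplex $\sigma$, a box $R(\sigma)=R_1(\sigma)\times\cdots\times R_k(\sigma)$, where each $R_i(\sigma)$ is $[n]$, $[n-1]$ or $\{0\}$;
\item for each face $\tau\subseteq\sigma$, a map $R(\sigma)\to R(\tau)$, written $x\mapsto x|_\tau$, whose $i$-th coordinate is $0$, or $x_i$, or (only if $R_i(\sigma)=[n-1]$) $x_i+1$.
\end{itemize}
The maps must be compatible with composition, and the choices must not depend on $n$. For each $n$, an indexing defines a complex $L$ with a simplex $(\sigma,x)$ for each $x\in R(\sigma)$, the faces of which are the $(\tau,x|_\tau)$. An index $i$ is \emph{idle} at a vertex $v$ of $H$ when $R_i(\sigma)=[n]$ for all simplices $\sigma$ containing $v$, and the maps between these simplices all have $i$-th coordinate $x_i$.

\begin{lemma}\label{complex}
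From a simple $k$-scheme $\cS$, where $k\geq2$, one can compute a finite simplicial $2$-complex $H$, a proper colouring of its vertices by $13$ colours, and an indexing of $H$ by $k$ indices, such that
\begin{enumerate}
\item[(i)] at each vertex of $H$, all but at most two indices are idle;
\item[(ii)] for each $n$, the complex $L$ is connected, simplicial and flag-no-square, and $\pi_1L\cong\cS[n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the tree with one central vertex and with set of leaves $[n]$. Let $E\subseteq T^k$ be the square complex of points having at most two coordinates that are not leaves. It is connected. It is also simply connected. Indeed, an edge-loop can be pushed off the vertices with two central coordinates, and it then becomes a sequence of moves, each changing one coordinate of a point of $[n]^k$. Moves in different coordinates commute up to homotopy, as they span a copy of $T\times T$. Sorting the moves by coordinate leaves $k$ loops, each in a tree.

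Form $E'$ by attaching to $E$ a loop $a(y)$ at $y$, for every letter $a$ and every $y\in[n]^k$. For a pattern $\rho$ with active index $i$, let $\Gamma_\rho\subseteq E'$ be the graph made up of all these loops and all the edges of $E$ in the $i$-th direction whose other coordinates are leaves. Attach $\Gamma_\rho\times[0,1]$ to $E'$ along $\Gamma_\rho\times\{0\}$.

For each $x$ that gives a relator from $\rho$, attach a disc to $\Gamma_\rho\times\{1\}$ as follows. Its boundary starts at the vertex obtained from $x$ by making the $i$-th coordinate central. For each factor $a(y)^{\pm1}$ of the relator in turn, it follows the edge to $y$, goes around the loop $a(y)^{\pm1}$, and returns. This makes sense because $y$ and $x$ agree outside the $i$-th coordinate. Do this for all patterns, and call the resulting complex $Z$. Retracting the cylinders and collapsing $E$ shows that $\pi_1Z\cong\cS[n]$.

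Forgetting indices maps $Z$ combinatorially onto a finite $2$-complex $Z_0$ that does not depend on $n$: it is built in the same way, from a tree with one leaf and with one disc per pattern. The cells over a given cell of $Z_0$ are indexed by a box. For a cell of $E$, the $j$-th index is the leaf in the closure of its $j$-th factor, or $0$ if that factor is the central vertex. Loops and discs are indexed by $y$ and $x$ as above, and cells of the cylinders by the indices of the cells of $\Gamma_\rho$ under them. The boundary incidences act on indices by formulae of the permitted kinds.

Let $H$ be the result of barycentrically subdividing $Z_0$ twice and then applying Lemma~\ref{nosquare}. Give each simplex the box of the open cell of $Z_0$ that contains its interior. Then $L$ is the corresponding subdivision of $Z$, which proves (ii). The second barycentric subdivision folds onto a triangle. So $H$ folds onto $D$, and the vertices of $D$ serve as the colours.

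For (i), let $v$ be a vertex of $H$. If $v$ is in the image of $\Gamma_\rho\times(0,1]$ or of a disc of $\rho$, then every index is idle at $v$ except perhaps the active index of $\rho$. Otherwise $v$ is in the image of $E'$, which meets none of the discs. Then $j$ is idle at $v$ unless the $j$-th coordinate of $v$ is central, and at most two coordinates are.
\end{proof}

Suppose now that $H$ is any indexed $2$-complex for which $L$ is connected, simplicial and flag-no-square. Suppose that for each vertex $v$ of $H$ we have a set $B(v)$ of indices that are idle at $v$, and that $B(v)\cap B(v')=\emptyset$ whenever $v$ and $v'$ are adjacent. For a simplex $\tau$, put $B(\tau):=\bigcup_{v\in\tau}B(v)$.

A simplex of the barycentric subdivision of $L$ is a chain $\sigma_0\subset\cdots\subset\sigma_j$ in $H$ together with some $x\in R(\sigma_j)$. Identify two of these when they have the same chain and their tuples agree outside $B(\sigma_0)$. This is compatible with passing to faces, so it defines a $\Delta$-complex $Q$ and a quotient map $L\to Q$. In effect, we forget the indices $B(v)$ on the cell dual to $v$.

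\begin{prop}\label{relhyp}
The map $\pi_1L\to\pi_1Q$ is injective, and $\pi_1Q$ is hyperbolic relative to its image.
\end{prop}

\begin{proof}
Allow the empty simplex of $H$, with $R(\emptyset)$ a point and $B(\emptyset)=\emptyset$. Define a cube complex $C$ with a cube $[\tau,\sigma;x]$ of dimension $|\sigma|-|\tau|$ for each $\tau\subseteq\sigma$ and each $x\in R(\sigma)$, where the coordinates of $x$ in $B(\tau)$ are disregarded. Its faces are the $[\tau',\sigma';x|_{\sigma'}]$ with $\tau\subseteq\tau'\subseteq\sigma'\subseteq\sigma$. Triangulating the cubes by chains shows that $C$ is the mapping cone of $L\to Q$, with cone point $o=[\emptyset,\emptyset]$. Orient each edge $[\tau,\sigma;x]$ \emph{upwards}, from $\tau$ to $\sigma$. Opposite sides of a square are oriented alike.

The link of $o$ is $L$. Consider another vertex $[\tau,\tau;x]$, and fix a representative $x\in R(\tau)$. The cubes containing it are the $[\tau',\sigma;y]$ with $\tau'\subseteq\tau\subseteq\sigma$ for which $y|_\tau$ agrees with $x$ outside $B(\tau)$. The sets $B(v)$, for $v\in\tau$, are disjoint and consist of indices that are idle at $v$. So such a cube amounts to
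\begin{itemize}
\item a simplex of $L$ containing $(\tau,x)$, together with
\item an element of $[n]^{B(v)}$ for each $v$ in a subset $\tau\smallsetminus\tau'$ of $\tau$.
\end{itemize}
So the link of this vertex is the join of $|\tau|$ discrete sets, which give the downward edges, with the link of $(\tau,x)$ in $L$, which gives the upward edges. In particular, it is a finite flag complex.

Make $C$ a complex of groups by placing $\pi_1L$ at $o$ and the trivial group on every other cell, with twisting elements given by a cocycle on the link of $o$ that defines the universal cover $\widetilde L$. The local development at $o$ is the cubical cone on $\widetilde L$. The fundamental group of this complex of groups is $\pi_1(C\smallsetminus\{o\})=\pi_1Q$, and the natural map from the local group at $o$ is $\pi_1L\to\pi_1Q$.

All the local developments have flag links, so they are non-positively curved. A non-positively curved complex of groups is developable, and its simply connected development is $\CAT(0)$ \cite[Theorem~III.$\mathcal{C}$.4.17]{BH}. So $\pi_1L$ injects, and $\pi_1Q$ acts on a $\CAT(0)$ cube complex $X$ with quotient $C$. The vertices over $o$ have as stabilizers the conjugates of $\pi_1L$, and all other cells have trivial stabilizers. It remains to prove that the $1$-skeleton of $X$ is hyperbolic and fine. Our description of the links gives, at every vertex of $X$:
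\begin{enumerate}
\item[(a)] each upward edge spans a square with each downward edge;
\item[(b)] the part of the link spanned by the upward edges is flag-no-square.
\end{enumerate}

A finite-dimensional $\CAT(0)$ cube complex is hyperbolic when its grids of hyperplanes are uniformly thin \cite[Theorem~1.3]{Genevois}. So it is enough to rule out hyperplanes $V_1,V_2,V_3$ and $W_1,W_2,W_3$ such that every $V_i$ crosses every $W_j$, while $V_2$ separates $V_1$ from $V_3$ and $W_2$ separates $W_1$ from $W_3$.

Suppose these exist. Relabel so that $V_1$ is on the lower side of $V_2$ and $W_1$ is on the lower side of $W_2$. Any hyperplane separating $V_1$ from $V_2$ also crosses $W_1$ and $W_2$, so we may assume there is none. Likewise, we may assume that none separates $W_1$ from $W_2$. The carriers of $V_1,V_2,W_1,W_2$ then intersect pairwise, and by Helly's property they share a vertex $u$. Consider the four edges at $u$ dual to these hyperplanes. The edge dual to $V_2$ goes upwards, since $u$ is on the same side of $V_2$ as $V_1$. The edge dual to $V_1$ does not span a square with it, so goes upwards too, by (a). The same holds for $W_2$ and $W_1$. The four edges therefore give a $4$-cycle with no diagonal among the upward edges at $u$, contrary to (b).

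Finally, every edge of $X$ has an endpoint with finite link, and so is in only finitely many squares. A circuit of length $\ell$ bounds a disc diagram with at most $\ell^2$ squares. As the circuit is embedded, the diagram is a topological disc, and any two of its squares are joined by a chain of squares meeting along edges. So only finitely many edges can occur on the circuits of length $\ell$ through a given edge. Thus the $1$-skeleton is fine.
\end{proof}

\begin{cor}\label{compress}
From a simple $39r$-scheme $\cS$ one can compute a triangular $38r$-scheme $\cS^-$ such that $\cS[n]\preceq\cS^-[n]$ for all $n$.
\end{cor}

\begin{proof}
Take $H$ from Lemma~\ref{complex}. Divide the indices into $39$ blocks of size $r$, and allot three blocks to each of the $13$ colours. At a vertex $v$ at most two indices fail to be idle, so one of the three blocks of its colour consists of idle indices. Let $B(v)$ be the first such block. Adjacent vertices receive different blocks. So $\cS[n]\cong\pi_1L\preceq\pi_1Q$ by Proposition~\ref{relhyp}.

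Every simplex of $Q$ retains at most $38r$ indices. Let $\cS^-$ have a letter for each chain $\sigma_0\subset\sigma_1$ of non-empty simplices of $H$. Name each edge of $Q$ by its letter and its retained indices, listed in order and padded with zeros to length $38r$. For each chain $\sigma_0\subset\sigma_1\subset\sigma_2$, take the pattern that reads the boundary of the triangles of $Q$ over that chain. Its variables are the indices outside $B(\sigma_0)$, with any of range $\{0\}$ replaced by $0$, and its set $J$ consists of those of range $[n-1]$. This is a triangular $38r$-scheme, and it does not depend on $n$.

The presentation complex of $\cS^-[n]$ is obtained from $Q$ by identifying all the vertices, adding loops for the generators that name no edge, and perhaps repeating some triangles. So $\cS^-[n]$ is the free product of $\pi_1Q$ with a free group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
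Put $d:=38r$. Every finitely presented group has a finite presentation whose relators all have the form $\alpha\beta\gamma^{-1}$ for generators $\alpha,\beta,\gamma$. List these presentations computably. Regard the $m$-th as a triangular $d$-scheme $\cP_m$, for $m\geq1$, by making every term $0$. Then $\cP_m[n]$ is the free product of the group it presents with a free group.

For each $e$, Lemma~\ref{machine} gives a simple $39r$-scheme $\cU_e$. By Corollary~\ref{compress} and Lemma~\ref{halve},
\[
g(e,m)\ :=\ \begin{cases}(\cU_e^-)^\times & \text{if } m=0,\\ \cP_m & \text{if } m\geq1\end{cases}
\]
is a total computable function whose values are triangular $d$-schemes. By Kleene's recursion theorem \cite[\S11.2]{Rogers}, there is an $e$ such that $\varphi_e(m)=g(e,m)$ for all $m$. Fix this $e$, and let $G_n:=\cU_e[n]$.

Apply Lemma~\ref{machine} with $m=0$. There is an $n_0$ such that for all $n\geq n_0$,
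\[
G_{2n}\ =\ \cU_e[2n]\ \preceq\ \cU_e^-[2n]\ \cong\ (\cU_e^-)^\times[n]\ \preceq\ \cU_e[n]\ =\ G_n .
\]
Let $G:=G_{n_0}$. By transitivity, $G_{2^jn_0}\preceq G$ for all $j\geq0$.

Suppose $P$ is a finitely presented group, and choose $m\geq1$ so that $P$ is a free factor of $\cP_m[n]$ for all $n$. By Lemma~\ref{machine} again, $P$ is a free factor of $G_{2^jn_0}$ when $j$ is large. So $P\preceq G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) A peripheral subgroup $P$ is undistorted, and quasi-geodesics with endpoints in $P$ stay within a distance of $P$ that depends only on their constants \cite[Lemma~4.15]{DS}. If $P$ is also hyperbolic, then any two such quasi-geodesics with the same endpoints are uniformly close. That is, $P$ is stable. Cocompact lattices acting on $\mathbb{H}^j$ have asymptotic dimension $j$, so the stable dimension of $G$ is at least $j$ for every $j$.

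(ii) Suppose $G$ has a universal acylindrical action on a $\delta$-hyperbolic space $Y$. There is an $\varepsilon$, depending only on $\delta$, such that every finite group of isometries of $Y$ has an orbit of diameter at most $\varepsilon$ \cite[Lemma~III.$\Gamma$.3.3]{BH}. By acylindricity there are $R$ and $N$ such that, for any two points at least $R$ apart, at most $N$ elements of $G$ move both by at most $\varepsilon$.

Take a peripheral subgroup $\langle z\rangle\times F$ with $z$ of infinite order and $F$ finite of order greater than $N$. It is virtually cyclic and hyperbolically embedded \cite[Proposition~4.28]{DGO}. So $z$ is loxodromic for some acylindrical action \cite[Theorem~1.4]{Osin}, and hence on $Y$. Choose $y\in Y$ with $\operatorname{diam}(Fy)\leq\varepsilon$. Every element of $F$ moves both $y$ and $z^jy$ by at most $\varepsilon$, and these points are at least $R$ apart for large $j$. This contradicts $|F|>N$.

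(iii) Suppose $G$ is hyperbolic relative to NRH subgroups $H_1,\ldots,H_l$. For $j\geq2$, let $A\cong\Z^j$ be a member of a peripheral structure $\mathcal{K}$. An infinite undistorted NRH subgroup is conjugate into a member of any peripheral structure \cite[\S4]{BDM}. So $A$ is contained in a conjugate $H$ of some $H_i$, and $H$ is contained in a conjugate $K$ of a member of $\mathcal{K}$. Since $A\cap K$ is infinite, almost malnormality of $\mathcal{K}$ forces $K=A$. So $H_i\cong\Z^j$. This cannot happen for every $j$.
\end{proof}

\section{Remarks}

\begin{remark}
Theorem~\ref{main} is sharp in two ways. By \cite{DG}, no further group can be peripheral in $G$. And ``peripheral subgroup'' cannot be replaced by ``free factor'' or by ``retract'', since those need no more generators than $G$ does. It can be replaced by ``quasi-retract'', by \cite[Theorem~4.31]{DGO}.
\end{remark}

\begin{remark}
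One can arrange that $G$ has Kazhdan's property~(T), so that it does not split at all. Apply the common quotient theorem of Arzhantseva, Minasyan and Osin \cite[Theorem~1.4]{AMO} to $G\ast\Z$ and an infinite hyperbolic group with property~(T). The quotient has property~(T) and is hyperbolic relative to a copy of $G$. So it is finitely presented, and by transitivity it also satisfies Theorem~\ref{main}.
\end{remark}

\begin{remark}
The group $G$ contains every finite group and has unsolvable word problem, as any group satisfying Theorem~\ref{main} must. So Corollary~\ref{cor} does not decide whether the three questions of the introduction have the same answers for torsion-free groups. For part~(iii), that is the second half of \cite[Question~1.5]{BDM}.
\end{remark}

\end{document}
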